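\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\Sh}{\mathit{Sh}}
\newcommand{\Loc}{\mathit{Loc}}
\newcommand{\muSh}{\mu\mathit{Sh}}
\newcommand{\muhom}{\mu\mathit{hom}}
\newcommand{\ssupp}{\mathit{ss}}
\newcommand{\sHom}{\mathcal{H}\mathit{om}}
\newcommand{\pD}{{}^p\!D}
\newcommand{\pH}{{}^p\!H}
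\newcommand{\ptau}{{}^p\tau}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title[The codimension three theorem over any field]{Expansions of complex Legendrian singularities\\ and the codimension three theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper proves that microlocal perverse sheaves, with coefficients in any field, extend uniquely across analytic subsets of codimension three in their support. For complex coefficients this is a theorem of Kashiwara--Vilonen, whose proof is analytic. We prove more generally that microlocal complexes with perverse degrees in $[0,a]$ extend uniquely across codimension $a+3$, and that this bound is sharp. The proof is topological: it expands the link of a Legendrian singularity and bounds the indices of the Reeb chords met along the way.
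\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper shows that microlocal perverse sheaves on a complex Legendrian variety do not see singularities of codimension three or more. This statement is known as the codimension three conjecture. Kashiwara--Vilonen~\cite{KV} proved it for holonomic microdifferential modules, and hence for sheaves of complex vector spaces. We prove it over every field, and extend it from perverse sheaves to complexes.

We begin with the statements, continue with an outline of the proof, and then discuss earlier work and the sources of our methods.

\subsection{Main results}

Fix a field $k$. Let $X$ be a complex manifold, and let $\Lambda$ be a closed complex Legendrian subvariety of an open subset of the projectivized cotangent bundle $P^*X$. No condition is placed on its singularities.

Write $\muSh_\Lambda$ for the sheaf of categories on $\Lambda$ of constructible microlocal complexes of $k$-vector spaces (see Sect.~\ref{ss complex}). At a general point of $\Lambda$, an object has a microstalk, which is a finite complex of vector spaces. For an integer $a\geq 0$, let
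$$
\muSh_\Lambda^{[0,a]}\subset \muSh_\Lambda
$$
consist of the objects whose microstalks lie in degrees $[0,a]$, in the perverse normalization. Thus $\muSh_\Lambda^{[0,0]}$ is the stack of microlocal perverse sheaves.

\begin{thm}\label{thm main}
Let $Y\subset\Lambda$ be a closed analytic subset of codimension at least $c$. The restriction functor
$$
\muSh_\Lambda^{[0,a]}(\Lambda)\longrightarrow \muSh_\Lambda^{[0,a]}(\Lambda\setminus Y)
$$
is fully faithful if $c\geq a+2$, and is an equivalence if $c\geq a+3$.
\end{thm}

Full faithfulness follows quickly from results of Kashiwara--Schapira~\cite{KS}. The content of the theorem is the existence of extensions. For every $a\geq0$, existence can fail when $c=a+2$; see Example~\ref{ex sharp}.

\begin{corollary}[Codimension three theorem]\label{cor three}
Over any field, a microlocal perverse sheaf on $\Lambda\setminus Y$ extends uniquely to $\Lambda$ whenever $Y$ has codimension at least three.
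\end{corollary}

The theorem produces sheaves from very little data. Here is an instance special to characteristic two.

\begin{corollary}\label{cor two}
Suppose the singular locus of $\Lambda$ has codimension at least three, and $k=\mathbb F_2$. Then $\Lambda$ carries a unique microlocal perverse sheaf with microstalks of rank one. If $\Lambda$ is finite over $X$, then locally on $X$ there is a perverse sheaf whose characteristic cycle is the cone over $\Lambda$ plus a multiple of the zero-section.
\end{corollary}

\subsection{Sketch of arguments}

Suppose for simplicity that $\Lambda$ has dimension $c$ and $Y$ is a point. After a contact transformation, $\Lambda$ is described by its front $H\subset\C^c\times\C$. This is a branched cover of a ball in $\C^c$, with sheets $t=t_i(x)$ which come together over $x=0$.

In this position, a microlocal sheaf is locally a constructible sheaf, but one known only up to local systems. An actual sheaf can be extended across $x=0$ by pushforward and truncation. The whole difficulty is therefore to represent a given microlocal sheaf by an actual sheaf over a small sphere $\Sigma=\{|x|=r\}$.

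To do so, we expand each point $t_i(x)$ of the $t$-plane to a circle of radius $u$. The difference between a sheaf and its expansion is insensitive to local systems. Hence for small $u$ these differences glue to an actual sheaf $K_u$ on $\Sigma\times\C$, singular along the points and the circles. If we can increase $u$ until the circles are far away, then what remains is the representative we seek.

The expansion is non-characteristic except at Reeb chords, which here are critical points on $\Sigma$ of the distances $|t_i-t_j|$. Passing a chord presents an obstruction in a group $\operatorname{Ext}^2$. We show that a chord of Morse index $\nu$ contributes only to degrees at least $\nu+1-a$. Now $\log|t_i-t_j|$ is pluriharmonic, and it grows as we leave the origin. This forces $\nu\geq c-1$. So the contributions lie in degrees at least $c-a$, and there is no obstruction once $c-a\geq 3$.

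\subsection{Motivations and earlier work}

A program of MacPherson, Gelfand and Vilonen~\cite{MV,GMV} seeks to describe perverse sheaves by linear algebra attached to the characteristic variety. One expects vector spaces on its components, maps from codimension one, and relations from codimension two. Corollary~\ref{cor three} says that nothing further is needed. Coefficients of positive characteristic matter here, because characteristic cycles of modular perverse sheaves carry information about decomposition numbers~\cite{VW}.

The closest earlier result is that of Kashiwara--Vilonen~\cite{KV}. Their proof rests on extension theorems for coherent analytic sheaves, and reaches perverse sheaves through the microlocal Riemann--Hilbert correspondence~\cite{A,W2}. It therefore needs complex coefficients. To our knowledge, Theorem~\ref{thm main} is new in positive characteristic, and for $a>0$ is new over every field. Their theorem also covers irregular modules, about which we say nothing.

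Our approach resembles Nadler's non-characteristic expansions~\cite{N}. He presents microlocal sheaves as sheaves near a front modulo local systems, a presentation we adopt, and expands the strata of the front into small sphere bundles. He shows that sheaves are unchanged, and points to short Reeb chords as the way in which such invariance should fail. We use an expansion of large radius, which does meet chords, and show that it remains non-characteristic in low cohomological degrees.

Several other ingredients are borrowed. The sheaf $K_u$ is an instance of Guillermou's doubling~\cite{G}, developed for singular Legendrians by Nadler--Shende~\cite{NS} and Kuo--Li~\cite{KL}. Guillermou also obtains quantizations by separating the two copies, in a setting without chords. The convolution kernels are those of Kashiwara--Schapira~\cite{KS2}. The index estimate combines the Levi form argument of Andreotti--Frankel, in its stratified form~\cite{GM}, with Milnor's use of curve selection~\cite{M}.

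\subsection{Summary of sections}

Sect.~\ref{s prelim} recalls the foundations we use and proves full faithfulness. Sect.~\ref{s link} chooses the link of a singularity and estimates the indices of its chords. Sect.~\ref{s exp} constructs the expansion and proves that it is unobstructed. Sect.~\ref{s ext} extends sheaves from the link and completes the proofs. An appendix lists the choices in the order they are made.

\section{Preliminaries}\label{s prelim}

\subsection{Conventions}

Categories are $\infty$-categories, functors are derived, and $\Hom$ denotes a complex. A \emph{sheaf} on a real analytic manifold $M$ is a locally bounded $\R$-constructible complex of $k$-vector spaces. These form a category $\Sh(M)$. A \emph{local system} is a sheaf with locally constant cohomology. We write $\ssupp(A)\subset S^*M$ for the singular support at infinity, so the zero-section is not recorded. On a complex manifold, we identify subsets of $P^*X$ with their preimages in $S^*X$.

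We use the following standard properties of sheaves of categories on a manifold. Equivalences are detected on stalks. Sections over a compact set form the colimit of sections over its neighborhoods. A sheaf may be specified by its values on compact sets, subject to this continuity and to Mayer--Vietoris for finite unions~\cite[Sect.~7.3.4]{L}. These conditions are preserved by filtered colimits.

\subsection{Sheaves modulo local systems}

Let $\varpi:S^*M\to M$ be the projection, and $L\subset S^*M$ a closed subanalytic isotropic subset. Let $\Sh_L$ consist of the sheaves with $\ssupp(A)\subset L$.

\begin{defn}
Let $\cQ_L$ be the sheaf of categories on $M$ associated to the presheaf of Verdier quotients $O\mapsto \Sh_L(O)/\Loc(O)$.
\end{defn}

If $L$ is the union of the conormals to a Whitney stratification $\cS$, then $\Sh_L$ consists of the $\cS$-constructible sheaves. In this case we write $\Sh_\cS$ and $\cQ_\cS$. They depend only on the stratified topological space.

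Let $\muSh^\R$ be the usual sheaf of microlocal categories on $S^*M$. It is obtained by localizing away from complexes whose singular support misses a given open set, and sheafifying. Its morphisms are given by $\muhom$~\cite[Thm.~6.1.2]{KS}.

\begin{lemma}\label{lem sato}
The sheaf of morphisms in $\cQ_L$ between sheaves $A,B$ is $\varpi_*(\muhom(A,B)|_{S^*M})$. In particular, $\cQ_L\to\varpi_*\muSh^\R$ is fully faithful, and so is $\cQ_L\to\cQ_{L'}$ for $L\subset L'$.
\end{lemma}

\begin{proof}
We compare stalks at a point $z$. Neither side changes if we modify $B$ by a local system, so we may assume $B_z=0$. On a small ball around $z$, the sheaf $B$ is then right orthogonal to local systems. Hence the first stalk is $\sHom(A,B)_z$. The same holds for the second, by the Sato triangle~\cite[Sect.~4.4]{KS}
$$
\sHom(A,k_M)\otimes B\longrightarrow \sHom(A,B)\longrightarrow \varpi_*(\muhom(A,B)|_{S^*M}).
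$$
\end{proof}

\subsection{Perverse sheaves}

We use the following facts about $\C$-constructible sheaves on a complex manifold $X$. They hold over any field; see~\cite[Ch.~X]{KS} and~\cite{S}.

\begin{enumerate}
\item[(P1)] A sheaf lies in $\pD^{[b,b']}$ if and only if, for every stratum $S$, its normal Morse group lies in degrees $[b-\dim S,\,b'-\dim S]$. Its characteristic variety is the union of the closures of the conormals to the strata with nonzero normal Morse group. Thus perverse cohomology sheaves, and their subobjects, have no new singular support.
\item[(P2)] If $i$ is a closed embedding of codimension $m$, then on sheaves for which it is non-characteristic, $i^*[-m]\simeq i^![m]$ is t-exact.
\item[(P3)] For $f$ holomorphic, the vanishing cycle functor $\phi_f(A)=(\Gamma_{\{\re f\geq0\}}A)|_{f=0}$ is t-exact.
\item[(P4)] If $A,B$ are perverse, then $\muhom(A,B)[\dim X]$ is perverse on $T^*X$.
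\end{enumerate}

\subsection{Complex microlocal sheaves}\label{ss complex}

Let $\muSh$ be the sheaf of categories on $P^*X$ associated to
$$
\Omega\longmapsto \Sh(X)/\{A \mid \ssupp(A)\cap\Omega=\emptyset\},
$$
and let $\muSh_\Lambda$ consist of the objects supported in $\Lambda$. Near a general point, $\Lambda$ is the conormal to a submanifold $S$. At a real covector over this point, an object is isomorphic to a constant sheaf $W_S[\dim S]$. We call $W$ its microstalk.

The following foundational results are due to Kashiwara--Schapira~\cite{KS}, Kashiwara--Kawai~\cite[Sect.~1.6]{KK}, Andronikof~\cite{A} and Waschkies~\cite{W}. See also~\cite{GMV,CKNS}.

\begin{thm}\label{thm found}
Let $p\in\Lambda$ have image $z\in X$.
\begin{enumerate}
\item Morphisms in $\muSh_\Lambda$ are given by the pushforward of $\muhom$ to $P^*X$.
\item A germ of complex contact transformation at $p$ induces an equivalence between the categories of microlocal sheaves on $\Lambda$ and on its image, preserving microstalks.
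\item There is such a transformation after which $p$ is isolated in $\Lambda\cap P_z^*X$.
\item If $p$ is isolated in $\Lambda\cap P^*_zX$, then every germ of $\muSh_\Lambda$ at $p$ is represented by a sheaf near $z$ whose singular support lies in the germ of $\Lambda$ at $p$.
\end{enumerate}
\end{thm}

\begin{lemma}\label{lem front}
If the projection $\varpi:\Lambda\to X$ is finite, then $\cQ_\Lambda\simeq\varpi_*\muSh_\Lambda$. An object has microstalks in degrees $[0,a]$ if and only if it is locally the image of a sheaf in $\Sh_\Lambda\cap\pD^{[0,a]}$.
\end{lemma}

\begin{proof}
The natural functor is fully faithful by Lemma~\ref{lem sato} and Theorem~\ref{thm found}(1). It is essentially surjective on stalks: apply Theorem~\ref{thm found}(4) at each point of the fiber and take the direct sum. If the microstalks of a representative $A$ lie in $[0,a]$, then by (P1), $\pH^i(A)$ is a local system for $i\notin[0,a]$. So we may truncate $A$. The converse is also (P1).
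\end{proof}

\begin{prop}\label{prop ff}
The functor of Theorem~\ref{thm main} is fully faithful if $c\geq a+2$.
\end{prop}

\begin{proof}
Let $\dim X=n+1$. The cone $Z\subset T^*X$ over $Y$ has dimension at most $n+1-c$. Locally, after a contact transformation, two given objects are represented by sheaves $A,B\in\pD^{[0,a]}$. By (P4), we have $\muhom(A,B)[n+1]\in\pD^{\geq -a}$. Hence its local cohomology sheaves satisfy
$$
\cH^j_Z(\muhom(A,B))=0\qquad\text{for } j<c-a.
$$
Thus restriction is an isomorphism on $H^j\Hom$ for $j\leq c-a-2$, and in particular for $j\leq 0$.
\end{proof}

It follows that extensions are unique when they exist, and that local extensions glue. The existence problem is therefore local on $\Lambda$.

\subsection{Normal position}

Let $U\subset\C^n$ be open. Write $(x,t)$ for points of $U\times\C$, and $(\xi,\tau)$ for covectors.

\begin{defn}
A closed analytic isotropic subset $\Lambda\subset P^*(U\times\C)$ is in \emph{normal position} if $\tau\neq0$ on $\Lambda$, and its front $H=\varpi(\Lambda)$ lies in $U\times\{|t|<1\}$.
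\end{defn}

In normal position, the maps $\Lambda\to H\to U$ are finite, since their fibers are compact analytic subsets of affine spaces. For every submanifold $U'\subset U$, real or complex, $U'\times\C$ is non-characteristic for $\Lambda$.

Every Legendrian germ can be put in normal position. Indeed, apply Theorem~\ref{thm found}(3) and choose coordinates so that $p=(0;dt)$. The front does not contain the $t$-axis, since otherwise $\Lambda$ would contain a curve on which $\tau\,dt$ is nonzero. It remains to shrink the neighborhood.

We will often use the following observation. Let $\Delta'\subset\Delta$ be concentric discs, with $\Delta'$ closed and $\Delta$ open. A sheaf on $U\times\Delta$ which is a local system outside $U\times\Delta'$ extends uniquely to a sheaf on $U\times\C$ with the same property.

\section{Links and chords}\label{s link}

Throughout this section and the next, $N\subset\C^c$ is a small ball around $0$. We are given $\Lambda\subset P^*(N\times\C)$ in normal position, whose front meets $\{0\}\times\C$ only at $(0,0)$. A sheaf on an open subset of $N\times\C$ is called \emph{admissible} if it lies in $\Sh_\Lambda\cap\pD^{[0,a]}$.

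\subsection{The difference sheaf}

Let $V\subset N$ be open and let $A$ be an admissible sheaf on $V\times\C$. Define maps $V\times\C\times\C\to V\times\C$ by
$$
p(x,g,t)=(x,g),\qquad q(x,g,t)=(x,t),\qquad \sigma(x,g,t)=(x,g+t).
$$
The \emph{difference sheaf} of $A$ is
$$
\cE=p_*\cP,\qquad \cP=\sHom(q^*A,\sigma^!A).
$$
Write $*$ for convolution in the last variable. By adjunction,
\begin{equation}\label{eq adj}
\Hom(B*A,A)\simeq\Hom(B,\cE)
\end{equation}
for sheaves $B$ on $V\times\C$, compatibly with shrinking $V$.

Introduce the closed analytic isotropic set
$$
\Lambda^\Delta=\{(x,t'-t;\,\xi'-\xi,\tau)\mid (x,t;\xi,\tau),\ (x,t';\xi',\tau)\in\Lambda\}.
$$
Its front $H^\Delta$ is finite over $N$, and meets $\{0\}\times\C$ only at $(0,0)$.

\begin{lemma}\label{lem diff}
The sheaf $\cE$ is $\C$-constructible with $\ssupp(\cE)\subset\Lambda^\Delta$, and $\ptau_{<c-a}\cE$ is a local system.
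\end{lemma}

\begin{proof}
We have $\cP=(q,\sigma)^!(\mathbb DA\boxtimes A)$, where $\mathbb D$ is Verdier duality. The embedding $(q,\sigma)$ has codimension $c$. It is non-characteristic because $\tau\neq 0$ on $\Lambda$. So $\cP\in\pD^{\geq c-a}$ by (P2), and the usual estimate bounds $\ssupp(\cP)$.

Over a bounded set of values of $g$, the sheaf $\cP$ is a local system for $|t|$ large. We may therefore compute $p_*\cP$ over a large closed disc, whose boundary contributes no singular support. The estimate for proper pushforwards gives $\ssupp(\cE)\subset\Lambda^\Delta$, and $\C$-constructibility follows from~\cite[Thm.~8.5.5]{KS}.

Since $p$ is smooth with connected fibers of dimension one, we have $\cE\in\pD^{\geq c-a-1}$. Moreover, for $Q=\pH^{c-a-1}(\cE)$, the perverse sheaf $p^*Q[1]$ is a subobject of $\pH^{c-a}(\cP)$; see~\cite[Sect.~4.2.6]{BBD}. By (P1), it is a local system for $|t|$ large. Hence $Q$ is a local system.
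\end{proof}

\subsection{Choice of link}

After shrinking $N$, fix a finite complex Whitney stratification $\cT$ of $N\times\C$ with the following properties. The complement of $H^\Delta$ is a stratum, every other stratum immerses into $N$, and $\Lambda^\Delta$ lies in the union of the conormals. Every difference sheaf is then $\cT$-constructible.

For $r>0$, set
$$
\Sigma=\{|x|=r\},\qquad M=\Sigma\times\C .
$$
Recall that a covector conormal to a stratum is \emph{nondegenerate} if it is not a limit of conormals to other strata.

We allow a change of coordinates $t\mapsto te^{-\ell(x)}$ with $\ell$ linear. After shrinking $N$, it preserves normal position. It acts on $\Lambda^\Delta$ and $\cT$ by $g\mapsto ge^{-\ell(x)}$.

\begin{lemma}\label{lem link}
After such a change of coordinates, there are arbitrarily small $r$ for which $M$ is transverse to $\cT$ and the following holds. Let $S$ be a stratum, and let $z$ be a critical point of $|g|$ on $S\cap M$ with $g(z)\neq0$. Then:
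\begin{enumerate}
\item The covector $d|g|$ at $z$ and the Hessian of $|g|$ on $S\cap M$ are nondegenerate.
\item The Morse index is at least $\dim_\C S-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
The open stratum has no such critical points, so let $S\subset H^\Delta$.

Fix any $\ell$ and work in the corresponding coordinates. Consider the points of $S$, with $x\neq0$, at which $d|x|^2|_S=0$. Consider also the points of $S$, with $x\neq0$ and $g\neq 0$, at which
\begin{equation}\label{eq lagrange}
d\log|g|\,\big|_S=\lambda\, d|x|^2\big|_S
\end{equation}
for some $\lambda\leq0$. Both sets are subanalytic. If either accumulated at $\{x=0\}$, it would contain an analytic arc leaving $(0,0)$. Along such an arc $|x|$ has positive derivative near the origin, and in the second case so does $|g|$. This is impossible. Thus for all small $r$, the submanifold $M$ is transverse to $S$, and every critical point satisfies \eqref{eq lagrange} with $\lambda>0$.

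At such a point, the Hessian of $\log|g|$ on $S\cap M$ is the restriction of the Hessian of $\log|g|-\lambda|x|^2$ on $S$. The Levi form of the latter is negative definite, since $\log|g|$ is pluriharmonic and $S$ immerses into $N$. The tangent space of $S\cap M$ contains a complex subspace of dimension $\dim_\C S-1$. A real quadratic form on $\C^m$ with negative definite Levi form has index at least $m$. This proves (2).

For (1), return to the original coordinates. Let $Z_S$ be the set of holomorphic covectors conormal to $S\cap\{g\neq0\}$ of the form $\eta\,dx+dg/g$. It is a complex manifold of dimension $c$, and $(x,\eta)$ immerses it into $T^*N$. The degenerate covectors form a $\C^\times$-conic analytic subset of positive codimension in the conormal bundle, so they have positive codimension in $Z_S$.

Critical points of $|ge^{-\ell}|$ on $S\cap M$ correspond to intersections of $Z_S$ with the translate $T^*_\Sigma N-d\ell$. Their Hessians are nondegenerate when the intersections are transverse. As $(\ell,r)$ varies, these translates sweep out $T^*(N\setminus 0)$ submersively. By Sard's theorem, for almost all $(\ell,r)$ the intersections are transverse and avoid the degenerate covectors. Choose $\ell$ so that this holds for almost all $r$, and then choose $r$ small.
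\end{proof}

Fix such coordinates and such an $r$. Write $\cE_M$ for the restriction of a difference sheaf to $M$, where it is defined.

\begin{corollary}\label{cor morse}
For $v>0$, the stalks of $\Gamma_{\{|g|\geq v\}}\cE_M$ along $\{|g|=v\}$ lie in degrees $\geq c-a-1$.
\end{corollary}

\begin{proof}
The stalk vanishes unless the point is critical for $|g|$ on its stratum $S\cap M$. At a critical point, stratified Morse theory~\cite{GM,S} identifies it with the normal Morse group, shifted up by the Morse index. By transversality, this normal Morse group is that of $\cE$ along $S$. Since $S$ is not open, Lemma~\ref{lem diff} and (P1) place it in degrees $\geq c-a-\dim_\C S$. Now apply Lemma~\ref{lem link}(2).
\end{proof}

\subsection{Chords}

Let $L\subset S^*M$ be the image of $\Lambda|_M$ under restriction of covectors. It is compact, subanalytic and isotropic. Regard the real covector $\tau$ as a vector in the Euclidean $t$-plane. On the locus $\tau\neq0$ of $S^*M$, introduce the flow
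$$
\chi_u(x,t;\xi,\tau)=(x,\,t-u\tau/|\tau|;\,\xi,\tau).
$$
We call $u>0$ a \emph{chord length} if $L\cap\chi_u(L)\neq\emptyset$.

\begin{lemma}\label{lem chords}
There are finitely many chord lengths.
\end{lemma}

\begin{proof}
A point of $L\cap\chi_u(L)$ gives a covector of $\Lambda^\Delta$, over $|g|=u$, whose restriction to $M$ is a multiple of $d|g|$. So $u$ is a critical value of $|g|$ on a stratum of $M$. By Lemma~\ref{lem link}(1), there are countably many such values. The chord lengths also form a bounded subanalytic subset of $\R$, so they are finite in number.
\end{proof}

\section{Expansion}\label{s exp}

We keep the notation of the preceding section. Call a section $\cF\in\cQ_L(M)$ \emph{admissible} if it is locally the image of the restriction of an admissible sheaf. Our goal is Proposition~\ref{prop lift}, which represents such a section by an actual sheaf.

\subsection{Kernels}

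For $u\geq0$, let $\kappa_u$ be the constant sheaf on the closed disc of radius $u$ in $\C$. For $u>0$, let $\kappa_{-u}$ be the constant sheaf on the open disc of radius $u$, extended by zero and shifted by $[2]$. Then $\kappa_u*\kappa_v\simeq\kappa_{u+v}$, and there are compatible maps $\kappa_v\to\kappa_u$ for $v\geq u$; see~\cite{KS2}. For closed discs these are the restriction maps, and for open discs they are extension by zero.

Let $T_u$ be convolution with $\kappa_u$ in the variable $t$. It is an autoequivalence, and is local over $\Sigma$. For $u\geq0$, the stalk of $T_uA$ at $(x,t)$ is the cohomology of $A$ on the closed disc of radius $u$ around $t$ in the fiber over $x$. If $\tau\neq0$ on $\ssupp(A)$, the standard estimate for convolutions gives
$$
\ssupp(T_uA)\subset\chi_u(\ssupp(A)).
$$

For $u\geq 0$, define the \emph{expansion}
$$
K_u(A)=\fib(T_uA\to A).
$$
For example, it takes a skyscraper to the constant sheaf on a punctured closed disc. It takes local systems to zero. It is a functor of $u$, with maps $K_v(A)\to K_u(A)$ for $v\geq u$.

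\subsection{Small radius}

\begin{prop}\label{prop double}
Let $\cF\in\cQ_L(M)$ be admissible. There are $\delta_0>0$ and a functor $u\mapsto K_u$ from $[0,\delta_0]^{op}$ to $\Sh(M)$ with the following properties.
\begin{enumerate}
\item There is a cover of $\Sigma$ by open sets $V\subset N$, with admissible sheaves $A_V$ on $V\times\C$, such that over $V\cap\Sigma$ we have an isomorphism of functors $K_\bullet\simeq K_\bullet(A_V|_M)$.
\item For $2u\leq\delta_0$, there is an exact triangle $T_uK_u\to K_{2u}\to K_u$.
\item For $0<u\leq\delta_0$, we have $K_u\simeq\cF[-1]$ as sections of $\muSh^\R$ over $L$.
\end{enumerate}
In particular, $K_0=0$ and $\ssupp(K_u)\subset L\cup\chi_u(L)$.
\end{prop}

\begin{proof}
Let $D(O)$ be the derived category of all sheaves of vector spaces on $O$. For a compact set $C\subset M$, put
$$
\cN(C)=\colim_{O\supset C,\ \delta\to0}\Fun([0,\delta]^{op},D(O)).
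$$
This is a filtered colimit of sheaves of categories specified on compact sets, so it defines a sheaf of categories $\cN$ on $M$.

For small $u$, the germ of $K_u(A)$ along $C$ depends only on $A$ in a given neighborhood of $C$. Thus $A\mapsto K_\bullet(A)$ is a morphism $\Sh_L\to\cN$. It kills local systems, so by the universal properties of quotients and sheafification it extends uniquely to $\cQ_L\to\cN$.

Apply this to $\cF$ on the compact set $\Sigma\times\{|t|\leq2\}$. We obtain a functor $K_\bullet$ near this set. Since $\cF$ vanishes on $\Sigma\times\{1\leq|t|\leq2\}$, so does $K_u$ for all small $u$. We extend it by zero to $M$.

For (1), fix $x\in\Sigma$. Along $\{x\}\times\C$, the section $\cF$ is supported at finitely many points $(x,t_j)$. Choose an admissible representative near each of them. For a small enough neighborhood $V$ of $x$, this representative is a local system away from a small disc around $t_j$, so it extends to an admissible sheaf on $V\times\C$. Let $A_V$ be the direct sum of these extensions. Its image agrees with $\cF$ along $\{x\}\times\{|t|\leq2\}$. Hence $K_\bullet$ and $K_\bullet(A_V|_M)$ agree after shrinking $V$ and the range of $u$. By compactness of $\Sigma$, a single $\delta_0$ suffices. In particular, each $K_u$ is bounded and constructible.

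For (2) and (3), we use that an isomorphism between two morphisms out of $\Sh_L$, both killing local systems, extends to $\cQ_L$.

Define $\cN'$ like $\cN$, using families indexed by the discrete set $(0,\delta]$ in place of functors. The operation $(B_u)\mapsto(T_uB_u)$ is an endomorphism of $\cN'$. For an actual sheaf $A$, the composition $T_{2u}A\to T_uA\to A$ gives a natural isomorphism
$$
T_uK_u(A)\simeq\fib(K_{2u}(A)\to K_u(A))
$$
of morphisms $\Sh_L\to\cN'$. This proves (2), after decreasing $\delta_0$.

Finally, replace $D(O)$ in the definition of $\cN'$ by sections of $\muSh^\R$ over $L\cap S^*O$. The natural map $A[-1]\to K_u(A)$ has cone $T_uA$. By Lemma~\ref{lem chords}, the singular support of this cone misses $L$ for all small $u>0$. So the map is a natural isomorphism with values in this last sheaf of categories. This proves (3), after decreasing $\delta_0$ again.
\end{proof}

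\subsection{Vanishing}

Fix $0<\delta\leq\delta_0/2$ such that no multiple of $\delta$ is a chord length. The following is our main estimate.

\begin{prop}\label{prop vanish}
For every $s\geq2\delta$, the complex $\Hom(K_\delta,T_sK_\delta)$ lies in degrees $\geq c-a$.
\end{prop}

\begin{proof}
Let $\pi:M\to\Sigma$ be the projection. For $u\in[0,\delta]$, put
$$
\cH_u=\pi_*\sHom(K_u,T_sK_\delta),\qquad h(u)=\Gamma(\Sigma,\cH_u).
$$
These are covariant in $u$, and $h(0)=0$. We must bound $h(\delta)$.

\medskip
{\em (Step 1)} We describe $\cH_u$ locally on $\Sigma$. Take $A=A_V$ as in Proposition~\ref{prop double}(1), with difference sheaf $\cE$. Since $M$ is non-characteristic for both $A$ and $\cE$, base change shows that $\cE_M$ satisfies \eqref{eq adj} for $A|_M$.

For $v>0$, let $e(v)$ be the pushforward to $V\cap\Sigma$ of the restriction of $\cE_M[-2]$ to $\{|g|<v\}$. For $0\leq u<v$, we obtain
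$$
\pi_*\sHom(T_uA|_M,T_vA|_M)\simeq\pi_*\sHom(\kappa_{u-v}*A|_M,A|_M)\simeq e(v-u).
$$
The transition maps in $u$ and $v$ become the restriction maps of $e$. There is no issue of coherence here, since the kernels $\kappa_{u-v}$ all lie in a single degree.

Put $f(v)=\fib(e(v+\delta)\to e(v))$. Then, as functors of $u$,
\begin{equation}\label{eq local}
\cH_u\simeq\Cone(f(s)\to f(s-u)).
\end{equation}
All the radii which appear are at least $s-\delta>0$.

\medskip
{\em (Step 2)} We claim that
\begin{equation}\label{eq above}
h(u_0)\simeq\lim_{u\downarrow u_0}h(u)\qquad\text{for } 0\leq u_0<\delta.
\end{equation}
Indeed, an open disc is the union of the smaller open discs, so $e(v_0)\simeq\lim_{v\uparrow v_0}e(v)$. By \eqref{eq local}, the analogous identity holds for $\cH_u$ locally, and hence globally. Global sections commute with limits.

\medskip
{\em (Step 3)} We claim that
\begin{equation}\label{eq below}
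\Cone\Big(\colim_{u\uparrow u_0}h(u)\to h(u_0)\Big)\in D^{\geq c-a}\qquad\text{for }0<u_0\leq\delta.
\end{equation}
Since $\Sigma$ is compact, global sections commute with filtered colimits. They are also left exact. So it suffices to prove the same bound for the stalks of the corresponding cone of the sheaves $\cH_u$.

For $v_0>0$, put
$$
J(v_0)=\colim_{v\downarrow v_0}\fib(e(v)\to e(v_0)).
$$
Its stalk at $x$ is the cohomology of the circle $\{x\}\times\{|g|=v_0\}$ with coefficients in $\Gamma_{\{|g|\geq v_0\}}\cE_M[-2]$. By Corollary~\ref{cor morse}, we have $J(v_0)\in D^{\geq c-a+1}$. By \eqref{eq local}, the cone in question is locally
$$
\fib\big(J(s-u_0+\delta)\to J(s-u_0)\big)[1].
$$
This lies in $D^{\geq c-a}$, as claimed.

\medskip
{\em (Step 4)} Let $j<c-a$ and $\alpha\in H^jh(\delta)$. Consider the pairs $(u,\beta)$ with $\beta\in H^jh(u)$ mapping to $\alpha$. Declare $(u',\beta')$ larger than $(u,\beta)$ if $u'\leq u$ and $\beta'$ maps to $\beta$.

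Every chain has an upper bound. Indeed, it has a cofinal sequence, and compatible classes along a sequence lift to the homotopy limit, which is computed by \eqref{eq above}. So there is a maximal pair $(u_0,\beta)$. If $u_0>0$, then \eqref{eq below} lifts $\beta$ to some $u<u_0$, contradicting maximality. Thus $u_0=0$, and $\alpha=0$.
\end{proof}

\subsection{Large radius}

\begin{prop}\label{prop lift}
If $c\geq a+3$, then every admissible $\cF\in\cQ_L(M)$ is the image of a sheaf in $\Sh_L(M)$.
\end{prop}

\begin{proof}
For $j\geq 0$, set $B_j=T_{j\delta}K_\delta$ and $L_j=\chi_{j\delta}(L)$. By our choice of $\delta$, the sets $L_j$ are pairwise disjoint. We have $\ssupp(B_j)\subset L_j\cup L_{j+1}$.

Applying $T_{j\delta}$ to the triangle of Proposition~\ref{prop double}(2) gives maps
$$
\theta_j:B_j\to B_{j+1}[1],\qquad \fib(\theta_j)\simeq T_{j\delta}K_{2\delta}.
$$
Thus $\ssupp(\fib(\theta_j))\subset L_j\cup L_{j+2}$. Since $c-a\geq3$, Proposition~\ref{prop vanish} gives
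\begin{equation}\label{eq ext2}
H^2\Hom(B_i,B_j)=0\qquad\text{for } j\geq i+2.
\end{equation}

Choose $m$ with $m\delta>3$. Starting from $G_{m+1}=0$ and $G_m=B_m$, we construct by descending induction exact triangles
$$
G_{j+1}\to G_j\to B_j
$$
such that, for $j<m$, the composition $B_j\to G_{j+1}[1]\to B_{j+1}[1]$ is $\theta_j$. To construct $G_{j-1}$, we must lift $\theta_{j-1}:B_{j-1}\to B_j[1]$ to $G_j[1]$. The obstruction lies in $H^2\Hom(B_{j-1},G_{j+1})$. This group vanishes by \eqref{eq ext2}, since $G_{j+1}$ is an iterated extension of $B_{j+1},\ldots,B_m$. We let $G_{j-1}$ be the fiber of a lift.

By the octahedral axiom, $\Cone(G_{j+2}\to G_j)\simeq\fib(\theta_j)$. So for $1\leq j\leq m$, the sheaf $G_0$ is an iterated extension of $\fib(\theta_{j-1})$ and of the $B_i$ with $i\neq j-1,j$. None of these has singular support on $L_j$. Therefore
$$
\ssupp(G_0)\subset L\cup L_{m+1}.
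$$
The set $L_{m+1}$ lies over $\{|t|>2\}$. Restrict $G_0[1]$ to $\{|t|<2\}$ and extend it outward as a local system. We obtain a sheaf $G\in\Sh_L(M)$.

The singular support of $G_1$ misses $L$. Hence $G\simeq K_\delta[1]\simeq\cF$ as microlocal sheaves along $L$, by Proposition~\ref{prop double}(3). Both $G$ and $\cF$ are supported on $L$, so Lemma~\ref{lem sato} shows that they are isomorphic in $\cQ_L(M)$.
\end{proof}

\section{Extension}\label{s ext}

\subsection{Filling in the center}

We first treat actual sheaves. Let $N$ and $\Lambda$ be as in Sect.~\ref{s link}, and let $\jmath:(N\setminus0)\times\C\to N\times\C$ be the inclusion.

\begin{prop}\label{prop fill}
Suppose $c\geq a+3$. If $G$ is an admissible sheaf on $(N\setminus0)\times\C$, then $\widetilde G=\ptau_{\leq a}\,\jmath_*G$ is an admissible extension of $G$.
\end{prop}

\begin{proof}
Choose a Whitney stratification whose conormals contain $\Lambda$ and in which $\{0\}\times\C$ is a union of strata. Then $\jmath_*G$ is constructible for it. Since $\jmath_*$ is left t-exact, $\widetilde G$ lies in $\pD^{[0,a]}$ and extends $G$. It is locally constant along $\{0\}\times\C^\times$, since the front meets $\{0\}\times\C$ only at the origin. The only components of $\ssupp(\widetilde G)$ which might lie outside $\Lambda$ are thus the conormals to $\{0\}\times\C$ and to $(0,0)$. We must exclude these two.

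Let $f(x)$ be a nonzero linear function, and set $\Phi=\phi_f(\jmath_*G)$. Since $\tau\neq0$ on $\Lambda$, the sheaf $\Phi$ is supported on $\{0\}\times\C$.

To compute its stalk at $(0,t)$, take a small disc $\Delta$ around $t$, and then a ball $V$ around $0$ so small that the front misses $V\times\partial\Delta$. The pushforward of $G|_{(V\setminus0)\times\Delta}$ to $V\setminus0$ is a local system $W$. It lies in degrees $\geq-c-1$, because $G\in\pD^{\geq0}$. The stalk is the colimit of the complexes
$$
\Gamma(V\setminus0,\ V\cap\{\re f<0\};\ W).
$$
Up to homotopy, this pair consists of a single cell of dimension $2c-1$. Hence $\Phi\in D^{\geq c-2}\subset\pD^{\geq c-2}$. Since $a<c-2$, (P3) gives
$$
\phi_f(\widetilde G)\simeq\ptau_{\leq a}\Phi=0.
$$

At $(0,t)$ with $t\neq0$, the covector $df$ lies only on the conormal to $\{0\}\times\C$, and $\phi_f$ computes the corresponding normal Morse group. So this component does not occur. At $(0,0)$, the covector $df$ can then lie only on the conormal to the point. So this component does not occur either.
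\end{proof}

\subsection{Proof of the main theorem}

By Proposition~\ref{prop ff}, it remains to construct extensions locally on $\Lambda$, assuming that $Y$ has codimension at least $a+3$.

\medskip
{\em (Step 1) Reduction to a stratum.} Put $\Lambda$ in normal position over $U\subset\C^n$. The image $Y'\subset U$ of $Y$ is analytic, of codimension at least $a+3$. By Proposition~\ref{prop ff}, we may replace $Y$ by the preimage of $Y'$. By Lemma~\ref{lem front}, our object is a section $\cF$ of $\cQ_\Lambda$ over $(U\setminus Y')\times\C$, locally represented in $\pD^{[0,a]}$.

After shrinking $U$, choose a finite complex Whitney stratification $\{U_\alpha\}$ of $U$ such that:
\begin{itemize}
\item $Y'$ is a union of strata;
\item the part $H_\alpha$ of the front over $U_\alpha$ is an unramified cover of $U_\alpha$;
\item the sets $H_\alpha$ and $(U_\alpha\times\C)\setminus H_\alpha$ form a Whitney stratification $\cS$ of $U\times\C$ whose conormals contain $\Lambda$.
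\end{itemize}
This is possible because $H\to U$ is finite. Each condition holds outside a nowhere dense analytic subset of a given stratum, so we can proceed by descending induction on dimension.

We extend $\cF$ across the strata of $Y'$ in order of decreasing dimension. Since local extensions glue, it suffices to work near a point of a stratum $Y_0$ which is open in $Y'$. From now on, let $c\geq a+3$ be the codimension of $Y_0$.

Over a neighborhood of this point, the front is a disjoint union of pieces, one for each point of the fiber. We treat them separately. Thus we may choose coordinates $(x,y)\in\C^c\times\C^{n-c}$ so that $Y_0=\{x=0\}$ and the fiber of $H$ over the origin is $\{t=0\}$. Let $V=\{|x|<r_0,\ |y|<r_0\}$, with $r_0$ small, and let $N=V\cap\{y=0\}$.

\medskip
{\em (Step 2) Passage to the link.} Restriction of covectors takes $\Lambda|_{N\times\C}$ to an isotropic set $\Lambda_N$ in normal position over $N$. It satisfies the hypotheses of Sect.~\ref{s link}. Choose coordinates and a radius $r<r_0$ as in Lemma~\ref{lem link}, and let $M=\Sigma\times\C$.

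Add to $\cS$ the strata $U_\alpha\times\{\infty\}$. By Whitney's conditions, the proper map
$$
(|x|,y):(V\setminus Y_0)\times\mathbb P^1\longrightarrow(0,r_0)\times\{|y|<r_0\}
$$
is a submersion on each stratum. Thom's first isotopy lemma identifies $(V\setminus Y_0)\times\C$, as a stratified space, with the product of $M$ and an open cell.

Constructible sheaves and local systems are unchanged under taking the product with a cell. Hence the sheaves of categories $\Sh_\cS$ and $\cQ_\cS$ on this product are pulled back from $M$, and restriction gives equivalences
\begin{equation}\label{eq thom}
\Sh_\cS((V\setminus Y_0)\times\C)\simeq\Sh_\cS(M),\qquad
\cQ_\cS((V\setminus Y_0)\times\C)\simeq\cQ_\cS(M).
\end{equation}

By (P2), the section $\cF|_M[c-n]$ is admissible. By Proposition~\ref{prop lift}, $\cF|_M$ is the image of a sheaf in $\Sh_L(M)\subset\Sh_\cS(M)$. By \eqref{eq thom}, $\cF$ is therefore the image of an $\cS$-constructible sheaf $G$ on $(V\setminus Y_0)\times\C$.

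Locally, $G$ agrees modulo local systems with a sheaf in $\Sh_\Lambda\cap\pD^{[0,a]}$. So $\ssupp(G)\subset\Lambda$, and by (P1), $\pH^i(G)$ is a local system for $i\notin[0,a]$. After truncating, we may assume $G\in\pD^{[0,a]}$.

\medskip
{\em (Step 3) Extension.} Let $\jmath:(V\setminus Y_0)\times\C\to V\times\C$ be the inclusion, and put $\widetilde G=\ptau_{\leq a}\,\jmath_*G$. This is an $\cS$-constructible extension of $G$ lying in $\pD^{[0,a]}$.

The slice $N\times\C$ is transverse to $\cS$. Restriction to it commutes with $\jmath_*$, and with perverse truncation up to the shift in (P2). It also preserves normal Morse groups. The proof of Proposition~\ref{prop fill} shows that, in the slice, the normal Morse groups vanish for both strata over $Y_0$. Hence they vanish for $\widetilde G$, and $\ssupp(\widetilde G)\subset\Lambda$.

The image of $\widetilde G$ in $\cQ_\Lambda(V\times\C)$ is the required extension of $\cF$. This proves Theorem~\ref{thm main}, and Corollary~\ref{cor three} is the case $a=0$. \qed

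\begin{proof}[Proof of Corollary~\ref{cor two}]
Near a smooth point, a contact transformation takes $\Lambda$ to the conormal of a smooth hypersurface. There a microlocal perverse sheaf is the same as a vector space with an automorphism, namely its vanishing cycles with their monodromy. Over $\mathbb F_2$ there is exactly one such object of rank one, and it has no nontrivial automorphisms. These objects therefore glue uniquely over the smooth locus. Corollary~\ref{cor three} extends the result uniquely to $\Lambda$, and Lemma~\ref{lem front} gives the last assertion.
\end{proof}

\subsection{Sharpness}

\begin{example}\label{ex sharp}
Let $c=a+2$, and work near $p=(0;dt)$ in $P^*(\C^c\times\C)$. Let $A_0,A_1,A_c$ be the constant perverse sheaves on the subspaces
$$
\{t=0\}\supset\{t=x_1=0\}\supset\{0\}.
$$
Let $\Lambda_0,\Lambda_1,\Lambda_c$ be their conormals, let $\Lambda$ be the union, and let $Y=\{p\}$. Restriction of constant sheaves gives maps
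$$
e:A_0\to A_1[1],\qquad e':A_1\to A_c[c-1].
$$

For nested linear subspaces, $\muhom$ from the constant sheaf on the larger to that on the smaller is the constant sheaf on the intersection of the conormals. The restriction map is its unit section. Now $\Lambda_0\cap\Lambda_c=\{p\}$, so $e'[1]\circ e$ is nonzero at $p$ and vanishes away from $p$. On the other hand, $\Lambda_1\cap\Lambda_c$ is a line, so a microlocal map $A_1\to A_c[c-1]$ is determined by its restriction to $\Lambda\setminus Y$.

Let $P=\fib(e)$, a perverse sheaf containing $A_1$. On $\Lambda\setminus Y$, the map $e'$ extends to a map $P\to A_c[c-1]$. Its fiber $\cF$ sits in a triangle
$$
A_c[a]\to\cF\to P,
$$
so its microstalks lie in degrees $[-a,0]$.

Suppose $\cF$ extended across $p$. By Proposition~\ref{prop ff}, the map from $A_c[a]$ would extend as well, and its cone would be isomorphic to $P$. The connecting map $P\to A_c[c-1]$ would then restrict to $e'$ on $A_1$. This forces $e'[1]\circ e=0$ at $p$, a contradiction. Thus $\cF[-a]$ is an object of $\muSh_\Lambda^{[0,a]}(\Lambda\setminus Y)$ which does not extend.
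\end{example}

\section{Appendix: order of choices}

We list the choices made in Sects.~\ref{s link}--\ref{s ext}. Each may depend on those before it.

First choose the normal position, the stratification $\cS$, a point of a stratum $Y_0$, and the slice $N$. These determine $\Lambda^\Delta$, for which we choose the stratification $\cT$.

Next choose the linear function $\ell$, and then the radius $r$, as in Lemma~\ref{lem link}. These determine the link $L$ and its chord lengths. Nothing so far depends on the microlocal sheaf.

Given the microlocal sheaf, choose $\delta_0$ as in Proposition~\ref{prop double}. Then choose $\delta\leq\delta_0/2$ with no multiple equal to a chord length, and finally $m$ with $m\delta>3$.

\end{document}
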